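# Which dynamics occur near a weakly split separatrix: open sets of universal area-preserving maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** An area-preserving map is called universal if its renormalized iterates approximate all area-preserving maps of a disc. Such maps are known to form residual sets. It is proved here that in the real-analytic category they fill open sets. The Chirikov standard map is shown to be universal for every sufficiently small nonzero parameter, and the area-preserving Hénon map for every parameter just after the birth of its fixed points. Intervals of universal maps are also found near each generically unfolded quadratic homoclinic tangency.

**Contents.** 1. Introduction. 2. An abstract model. 3. Main theorem. 4. Preliminary results. 5. Proof of Theorem 1. 6. Applications to explicit models. 7. Which dynamics occur for the standard and Hénon maps. 8. Appendix.

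## 1. Introduction

A classical aim of the theory of dynamical systems is to describe all motions of a given system. This can be done for integrable systems and for uniformly hyperbolic ones. Between these classes lie systems for which no such description is possible, because their iterates, viewed in suitable coordinates on small domains, approximate every system of the same dimension. These systems are called universal. They were introduced in the $C^1$ setting by Bonatti and Díaz [4], and for area-preserving maps in high regularity by Turaev [26]. Gonchenko, Turaev and Shilnikov [15] proved that they form a residual subset of the area-preserving Newhouse domain, in the smooth and analytic categories. Gelfreich and Turaev [14] proved that they are generic among maps with an elliptic periodic point. For recent developments see Mints and Turaev [19], and Garrido and Martín [10], who treat a family of models of celestial mechanics with an unbounded number of bodies.

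The genericity theorems use a new perturbation for each map to be approximated. They say nothing about a given map, and they leave open whether universal area-preserving maps have interior points, or occupy positive measure in a natural family. The usual test cases are the standard map and the Hénon map,
$$S_k(x,y)=(x+y+k\sin x,\ y+k\sin x),\qquad H_a(x,y)=(y,\ a-x-y^2).$$
Particular phenomena have been found in them one at a time. Duarte [6, 7] obtained persistent tangencies and abundant elliptic islands. Gorodetski [16] proved that the stochastic sea has dimension two for a residual set of large $k$. Positive metric entropy at large $k$ was recently obtained in [21, 22].

In this paper we prove that **universal maps fill open sets of real-analytic area-preserving maps, and that $S_k$ is universal for every sufficiently small $k\ne0$**.

We start from an observation of Chirikov [5]. Near a slow separatrix with a sinusoidal splitting, the return map is close to a standard map, whose parameter depends on the distance to the separatrix and runs through a fine geometric progression. We iterate this observation indefinitely. The following points distinguish the paper from earlier work.

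1. No parameter is excluded and no perturbation is made. The next separatrix has a splitting much smaller than the error in Chirikov's approximation, so it might fail to split. We show by complex interpolation that this can happen only for a minority of the terms of the progression. The only lower bound needed for the iteration is Lazutkin's formula [17] for $S_k$ itself, proved by Gelfreich [11].
2. Universality needs arbitrarily many independent parameters, which in [15, 26] come from perturbations. Here the map has to supply them. A composition of $m$ quadratic Hénon maps with total Jacobian one has $2m-1$ moduli (cf. [9]), and we obtain all such compositions from $m$ independent tangencies. The surplus gives one more tangency at each stage.
3. The result applies to maps given by formulas. For instance, all but finitely many of the maps $S_{1/n}$ and $H_{-1+1/n}$ are universal.

**Structure of the paper:** Section 2 defines weak loops, and Section 3 states the abstract result, Theorem 1. Section 4 collects preliminary estimates and ends with a scheme of the proof, which is carried out in Section 5. Section 6 deduces Theorem 2 for the standard map, Theorem 3 for the Hénon map and Theorem 4 for homoclinic tangencies. Section 7 gives a corollary. The Appendix contains an interpolation estimate.

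The following conventions are used.

1. "Area-preserving" means preserving $dx\wedge dy$. A holomorphic map is *real* if it commutes with complex conjugation.
2. Convergence of real maps is $C^\infty$ convergence on compact sets. For real holomorphic maps it follows from locally uniform convergence.
3. $C$ and the constants in $O(\cdot)$ depend only on the data fixed in the given argument.
4. $\mathsf T_{2\pi}(x,y):=(x+2\pi,y)$.

## 2. An abstract model

Throughout, $\mathcal M$ is the plane, the cylinder or the torus, written as a quotient of $\mathbb R^2$ by translations, and $f$ is a real-analytic area-preserving diffeomorphism of $\mathcal M$.

**Definition 2.1 (Universal maps).** A *renormalized iterate* of $f$ is a map $\chi^{-1}\circ f^n\circ\chi$, where $n\ge1$ and $\chi$ is a real-analytic embedding of a planar disc in $\mathcal M$ with constant Jacobian. The map $f$ is *universal* if every area-preserving $C^\infty$ embedding of the closed unit disc in $\mathbb R^2$ is a limit of renormalized iterates of $f$.

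For an area-preserving diffeomorphism $g$ of $\mathbb R^2$, write $g^*(y\,dx)-y\,dx=dA_g$ and put $\hat g(z,s):=(gz,\,s+A_g(z))$. A pair $(g,g')$ of lifts of $f^n$ and $f^{n'}$, with $n>n'\ge0$, is *exact* if $\hat g$ and $\hat g'$ commute. The pair $(g,\mathrm{id})$ is always exact. If $(g,g')$ is exact, then so is $(g'^{-1}g^m,g)$ for $m\ge2$.

A *chart* is a real-analytic embedding $\chi$, with constant Jacobian, of an open subset of $\mathbb R^2$ in the covering plane. We say that $g$ *reads as* a real holomorphic map $F$ if $g\circ\chi=\chi\circ F$ at all real points of the domain of $F$.

**Definition 2.2 (Weak loops).** Fix the following data.

- **Limit flow.** $X$ is a bounded, real holomorphic, divergence-free vector field on a bounded domain $\Omega\subset\mathbb C^2$. It has a zero at the origin with eigenvalues $\pm1$. There is a real translation $\mathsf T$, possibly the identity, with $X\circ\mathsf T=X$ on a ball $\Omega_0$ about the origin.
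- **Separatrix.** $\gamma$ is a nonconstant real trajectory of $X$ with $\gamma(-\infty)=0$ and $\gamma(+\infty)=\mathsf T0$. It extends holomorphically, with values in $\Omega$, to a strip slightly wider than $|\operatorname{Im}\tau|\le\rho$, where $0<\rho<\pi$.
- **Constants.** $C_0>0$ and $0<\kappa<4\pi\rho$.

We say that $f$ has a *weak loop of size $\varepsilon>0$* if there are an exact pair $(g,g')$ and a chart $\chi$ with the following properties.

1. **Slow dynamics:** $g$ reads as a map $F$ on $\Omega$ with $\sup|F-\mathrm{id}-\varepsilon X|<C_0\varepsilon^2$.
2. **Identification:** $g'$ reads as a map $T$ on $\Omega_0$ with $\sup|T-\mathsf T|<\varepsilon$.
3. **Injectivity:** $\chi$ followed by the projection to $\mathcal M$ is injective within distance $1$ of $\gamma(0)$.
4. **Splitting:** the separatrices $\gamma^u,\gamma^s$ of $F$ that are close to $\gamma$ (see Lemma 4.3) cross at a point $\gamma^u(\tau)$, with $\tau$ real and $|\tau|<\rho/4$, at an angle greater than $e^{-\kappa/\varepsilon}$.

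**Remark 2.3.** The angle is at most of exponential order $e^{-2\pi\rho/\varepsilon}$, by the bound of Fontich and Simó [8]. Condition 4 only asks that it be exponentially larger than the square of this bound.

## 3. Main theorem

**Theorem 1 (Weak loops force universality).** *For any data in Definition 2.2 there is $\varepsilon_0>0$ such that every map $f$ with a weak loop of size $\varepsilon<\varepsilon_0$ is universal.*

**Remark 3.1.** For fixed $\varepsilon$, conditions 1–4 persist under uniformly small changes of $F$ and $T$. Thus Theorem 1 gives open sets of universal maps, which are described in Section 6.

**Remark 3.2.** Analyticity is essential to the proof, and openness in the $C^r$ topology is not claimed. We do not estimate $\varepsilon_0$, or the sizes of the discs on which the renormalized iterates live.

## 4. Preliminary results

### 4.1. Limits of renormalized iterates

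Let $\mathcal R(f)$ be the set of real-analytic area-preserving diffeomorphisms of $\mathbb R^2$ that are limits of renormalized iterates of $f$, on discs exhausting the plane.

**Lemma 4.1.** *Let $G_N\in\mathcal R(f)$, or let $G_N=f$. Let $\chi_N$ be real-analytic embeddings of discs exhausting the plane, whose Jacobians, divided by suitable constants, tend to $1$. If $n_N\ge1$ and $\chi_N^{-1}G_N^{n_N}\chi_N$ converges to a real-analytic diffeomorphism $G$ of $\mathbb R^2$, then $G\in\mathcal R(f)$. In particular, $\mathcal R(f)$ is closed and is invariant under conjugacies with constant Jacobian.*

*Proof.* Let $\varrho_N\to1$ be the normalized Jacobian. Composing $\chi_N$ with the inverse of $(x,y)\mapsto(x,\int_0^y\varrho_N(x,t)\,dt)$ makes its Jacobian constant and does not change the limit. For each $N$, the first $n_N$ iterates of a compact disc form a compact set. Replace $G_N$ by a renormalized iterate of $f$ that is sufficiently close to it near this set, and compose the two embeddings. ∎

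For $m$-periodic real sequences $c_i\ne0$ and $\mu_i$, consider the recurrence
$$y_i^2+\mu_i=c_{i-1}y_{i-1}+c_iy_{i+1}.\tag{4.1}$$
Its *period map* $(y_{-1},y_0)\mapsto(y_{m-1},y_m)$ is area-preserving. Let $\mathcal Q_m$ be the set of these maps.

**Lemma 4.2.** *If $\mathcal Q_m\subset\mathcal R(f)$ for all $m\ge2$, then $f$ is universal.*

*Proof.* This is a variant of Turaev's approximation theorem [26], by the Lie algebra argument of Andersén and Lempert [1]. Let $\mathcal G$ be the group generated by the maps $h_P(x,y)=(y,P(y)-x)$ with $\deg P\le2$. Since $h_0^4=\mathrm{id}$ and $h_P^{-1}=h_0^3h_{-P}h_0^3$, each element of $\mathcal G$ is a limit of products of at least two maps $h_{P_i}$, with $P_i(y)=p_i(y-q_i)^2+r_i$ and $p_i\ne0$. The substitution $y_i\to q_i+p_i^{-1/3}y_i$ brings the corresponding recurrence to the form (4.1). Hence $\mathcal G\subset\mathcal R(f)$.

Let $\mathfrak g$ consist of the polynomial Hamiltonians all of whose time-$t$ maps are limits of elements of $\mathcal G$ on their domains. By the Lie–Trotter formulas, $\mathfrak g$ is a Lie algebra under the Poisson bracket. It contains $x^j$ and $y^j$ for $j\le3$, and hence all quadratic forms. These act irreducibly on the forms of each degree, and $\{x^3,x^{d-1}y\}=3x^{d+1}$. So $\mathfrak g$ contains all polynomials.

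Finally, let $\psi$ be an area-preserving embedding of the disc. The path $(\psi(tz)-\psi(0))/t$ and a path of affine maps show that $\psi$ is the time-one map of a time-dependent Hamiltonian. Approximate this Hamiltonian by polynomials that are piecewise constant in time. ∎

### 4.2. Separatrices of complex maps close to the identity

Let $\mathcal F_\varepsilon$ be the set of all holomorphic maps $F$ on $\Omega$ with $\sup|F-\mathrm{id}-\varepsilon X|<C_0|\varepsilon|^2$. They need not be real or area-preserving. Put
$$U:=\{|\operatorname{Im}\tau|+2|\operatorname{Re}\tau|<\rho'\},$$
where $\rho'>\rho$ is close to $\rho$ and may be decreased finitely many times. This rhombus contains the disc $|\tau|\le\rho/3$.

For general data we take $\varepsilon>0$. We also use the *pendulum data*
$$X=(y,\sin x),\quad \mathsf T=\mathsf T_{2\pi},\quad \gamma(\tau)=\Big(4\arctan e^\tau,\frac2{\cosh\tau}\Big),\quad \rho=\frac\pi2-\delta,\quad\kappa=11,$$
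with $0<\delta\le1/10$. For these we allow complex $\varepsilon$ with $|\arg\varepsilon|\le\pi/4$. The lines $\tau+\mathbb R\varepsilon$, $\tau\in U$, stay away from the slits $\{it:|t|\ge\pi/2\}$, so $\gamma$ is bounded on them. We let $\Omega$ be a bidisc about the origin, depending on $\delta$, that contains the unit neighbourhood of their image, and we let $\Omega_0$ be the unit ball.

**Lemma 4.3.** *For small $\varepsilon$, each $F\in\mathcal F_\varepsilon$ has unique fixed points $P^u$ near $0$ and $P^s$ near $\mathsf T0$. The unstable multiplier of $P^u$ is $e^\lambda$, with $\lambda=\lambda(F)=\varepsilon+O(\varepsilon^2)$. The unstable manifold of $P^u$ and the stable manifold of $P^s$ have holomorphic parametrizations $\gamma^u,\gamma^s$ on $U$, which tend to $\gamma$ uniformly as $\varepsilon\to0$, and*
$$F(\gamma^u(\tau))=\gamma^u(\tau+\lambda).$$
*These objects depend holomorphically on $F$ and are real for real $F$.*

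*Proof* (cf. [8]). The fixed points and multipliers are given by the implicit function theorem applied to $(F-\mathrm{id})/\varepsilon=X+O(\varepsilon)$. Write $F(P^u+z)=P^u+Bz+\varepsilon N(z)$ with $N=O(|z|^2)$. Near $-\infty$ we have $\gamma(\tau)=\Gamma_0(e^\tau)$, where $\Gamma_0$ is a holomorphic immersion at $0$.

We seek $\Gamma(u)=\sum_{n\ge1}\Gamma_nu^n$ with $F(P^u+\Gamma(u))=P^u+\Gamma(e^\lambda u)$. Let $\Gamma_1$ be the spectral projection of $\Gamma_0'(0)$ to the unstable line. The other coefficients must satisfy
$$\Gamma_n=\varepsilon(e^{n\lambda}-B)^{-1}[N\circ\Gamma]_n,\qquad n\ge2.$$
Since $\operatorname{Re}\lambda\ge|\varepsilon|/2$, the matrices $\varepsilon(e^{n\lambda}-B)^{-1}$ are uniformly bounded. They tend to $(n-DX(0))^{-1}$. The system is therefore a contraction in the algebra of absolutely convergent power series on a small disc determined by $X$ and $\gamma$, and $\Gamma\to\Gamma_0$ inside this disc.

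Put $\gamma^u(\tau)=F^n(P^u+\Gamma(e^{\tau-n\lambda}))$, with $n|\varepsilon|$ large and bounded. Convergence of the Euler scheme along the lines $\tau+\mathbb R\varepsilon$ gives $\gamma^u\to\gamma$. For $\gamma^s$, use $F^{-1}$. ∎

### 4.3. A periodic splitting function

The curve $\gamma$ is an injective immersion on $\overline U$. Indeed, $\gamma(\tau)=\gamma(\tau')$ implies $e^\tau=e^{\tau'}$ by flowing to $-\infty$, and $\rho'<\pi$. Fix a real holomorphic field $\mathbf n(\tau)$ with $\det(\dot\gamma,\mathbf n)=1$. Then $(\tau,e)\mapsto\gamma^s(\tau)+e\,\mathbf n(\tau)$ gives coordinates on a fixed neighbourhood of $\gamma(U)$. Let $E$ be the second coordinate, and put $D:=E\circ\gamma^u$.

**Lemma 4.4.** *For small $\varepsilon$ and $F\in\mathcal F_\varepsilon$, we have $D=e^{\omega}\Phi$ near $[-i\rho,i\rho]$, where $\omega$ is holomorphic, $|\omega|\le C$, and*
$$\Phi(\tau)=\sum_{n\in\mathbb Z}\Phi_ne^{2\pi in\tau/\lambda},\qquad|\Phi_n|\le Ce^{-2\pi|n|\rho\operatorname{Re}(1/\lambda)}.\tag{4.2}$$
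*The coefficients $\Phi_n=\Phi_n(F)$ are holomorphic in $F$. For real $F$ the functions $\omega,\Phi$ are real, and the factorization and the bound on $\omega$ hold on $|\tau|\le\rho/3$.*

*Proof.* The function $E\circ F-E$ is $O(\varepsilon)$ and vanishes on $\{E=0\}$. By the Schwarz lemma, $E\circ F=(1+O(\varepsilon))E$. Hence $D(\tau+\lambda)=e^{\ell(\tau)}D(\tau)$, with $\ell=O(\lambda)$ holomorphic on $U$.

We remove $\ell$ with a cotangent kernel, as in [17]. Take $\rho<\rho_1<\rho_2<\rho'$. For $|\operatorname{Re}\tau|<3|\lambda|$ and $|\operatorname{Im}\tau|<\rho_1$, put
$$\omega(\tau)=\frac1{2i\lambda}\int_{-i\rho_2}^{i\rho_2}\ell(\zeta)\cot\frac{\pi(\zeta-\tau)}\lambda\,d\zeta.$$
The path goes horizontally to the line $\operatorname{Re}\zeta=\operatorname{Re}(\tau-\lambda/2)$, follows it, and returns horizontally. It stays at distance at least $|\lambda|/C$ from the poles, so $|\omega|\le C$. It can be kept locally fixed, so $\omega$ is holomorphic in $\tau$ and $F$. The residue at $\zeta=\tau$ gives $\omega(\tau+\lambda)-\omega(\tau)=\ell(\tau)$.

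Thus $\Phi=De^{-\omega}$ is bounded and $\lambda$-periodic. Computing its Fourier coefficients on the segments $\mp i\rho+[0,1]\lambda$ gives (4.2). For real $F$, the difference equation extends $\omega$ to the disc in $O(1/\lambda)$ steps of size $O(\lambda)$. ∎

**Lemma 4.5.** *Let $F\in\mathcal F_\varepsilon$ be real and satisfy condition 4 of Definition 2.2, with angle $\alpha$. Then $|\Phi_1|\ge\varepsilon\alpha/C$ for small $\varepsilon$.*

*Proof.* At the crossing, $D=0$ and $|D'|\ge\alpha/C$, so $|\Phi'|\ge\alpha/C$. On the real axis, (4.2) gives $|\Phi'|\le C\varepsilon^{-1}(|\Phi_1|+e^{-4\pi\rho/\varepsilon})$. The last term is negligible because $\kappa<4\pi\rho$. ∎

We need one known lower bound.

**Lazutkin's formula** ([17], proved in [11]; see [23] for $\Theta\ne0$). *As $k\to0^+$, the unstable separatrix of $(0,0)$ and the stable separatrix of $(2\pi,0)$ for $S_k$ cross at their first intersection with $x=\pi$, at the angle*
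$$(\pi\Theta+o(1))\,k^{-1}e^{-\pi^2/\sqrt k},\qquad\Theta=1118.82\ldots\tag{4.3}$$

### 4.4. Scheme of the proof

1. A weak loop produces a *layer*, that is, a family of very accurate copies of an explicit map $M_{\eta,K}$, with $K$ in a fine geometric progression (§5.1).
2. The copies with small $K$ are close to the pendulum. One of them splits enough to produce a finer layer, for which the argument can be repeated (§5.2).
3. Arbitrarily fine layers give all maps of $\mathcal Q_2$ with $c_0=c_1$ (§5.3).
4. These give $\mathcal Q_2$, and $\mathcal Q_m$ gives $\mathcal Q_{m+1}$ (§5.4 and §5.5). Lemma 4.2 then applies.

## 5. Proof of Theorem 1

### 5.1. From a weak loop to a layer

We use the separatrix map [27, 5] in the form
$$M_{\eta,K}(x,y)=\big(x+\eta^{-1}\log(1+\eta y'),\ y'\big),\qquad y'=y+K\sin x,$$
so that $M_{0,K}=S_K$. See [24] for rigorous versions in other settings. Put
$$B_\lambda:=\{|\operatorname{Re}x|<\lambda^{-1/3},\ |\operatorname{Im}x|<\tfrac13\log(1/\lambda),\ |y|<\lambda^{-1/3}\}.$$

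**Definition 5.1.** The map $f$ has a *$(\lambda,\sigma)$-layer* if there is a progression $\mathcal K=K_0e^{\lambda\mathbb Z}$, $K_0>0$, with the following property. For each $K\in\mathcal K\cap[\lambda^3,\lambda^{-1/3}]$, some exact pair reads as a pair of maps on $B_\lambda$ within $\sigma$ of $(M_{\lambda/2\pi,K},\mathsf T_{2\pi})$, in a chart that projects injectively to $\mathcal M$.

**Proposition 5.2.** *There is $c>0$ with the following property. Suppose that $\varepsilon$ is small, conditions 1–3 of Definition 2.2 hold, and $|\Phi_1(F)|\ge e^{-\kappa/\varepsilon}$. Then $f$ has a $(\lambda,e^{-c/\lambda})$-layer, with $\lambda=\lambda(F)$. For the pendulum data one can take $c=c_*$ independent of $\delta$ and $C_0$.*

*Proof.* *Step 1: coordinates near the saddle.* The multipliers of $P^u$ are $e^{\pm\lambda}$. Let $P^u+\Gamma^u(u)$ and $P^u+\Gamma^s(v)$ be the parametrizations of its invariant manifolds constructed as in Lemma 4.3, with limits $\gamma(\log u)$ and $\mathsf T^{-1}\gamma(-\log v)$. Let $J(u,v)$ be the Jacobian of $\Gamma^u(u)+\Gamma^s(v)$ divided by its value at the origin, and put
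$$\Psi(u,v)=P^u+\Gamma^u\big(u/J(0,v)\big)+\Gamma^s\big(v/J(u,0)\big).$$
The Jacobian of $\Psi$ is constant on the two axes. In these coordinates $F=(uF_1,vF_2)$, with $F_1(u,0)=e^\lambda$ and $F_2(0,v)=e^{-\lambda}$. Area preservation on the axes gives $F_2(u,0)=e^{-\lambda}$ and $F_1(0,v)=e^\lambda$. Hence, on a fixed bidisc, $F$ is
$$(u,v)\mapsto\big(e^\lambda u(1+O(uv)),\ e^{-\lambda}v(1+O(uv))\big).\tag{5.1}$$

*Step 2: outgoing and incoming coordinates.* Fix a large $L$, let $n=\lfloor L/\lambda\rfloor$, and define
$$\Psi^u(\tau,h)=F^n\Psi(e^{\tau-n\lambda},he^{n\lambda-\tau}),\qquad\Psi^s(\tau,h)=F^{-n}T\,\Psi(he^{\tau+n\lambda},e^{-\tau-n\lambda}).$$
Their Jacobians equal the same constant at $h=0$. A change $h\mapsto h+O(h^2)$ in each makes them constant, and we keep the notation. We have $\Psi^u(\tau,0)=\gamma^u(\tau)$. Since $T$ commutes with $F$, the curve $\Psi^s(\cdot,0)$ lies on the stable manifold of $P^s$.

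As $\varepsilon\to0$, both maps converge to local biholomorphisms that equal $\gamma(\tau)$ at $h=0$. So $G=(\Psi^s)^{-1}\Psi^u$ is holomorphic, bounded and area-preserving near a bidisc $|\tau|,|h|\le r$. Here $r\le\rho/3$ depends only on the flow near the real separatrix and on a lower bound for $\rho$.

In either coordinate system $F$ is $O(\lambda)$-close to the identity. By (5.1) and the Schwarz lemma it has the form
$$(\tau,h)\mapsto\big(\tau+\lambda+O(\lambda h),\ h+O(\lambda h^2)\big).\tag{5.2}$$
Write $G(\tau,0)=(\tau+b(\tau),\phi(\tau))$. Then $b,\phi\to0$ uniformly, and
$$b(\tau+\lambda)=b(\tau)+O(\lambda\phi(\tau)),\qquad\phi(\tau+\lambda)=\phi(\tau)\big(1+O(\lambda\phi(\tau))\big).\tag{5.3}$$
Both $E$ and the incoming coordinate $h$ vanish simply on the stable manifold, also in the limit. Lemma 4.4 therefore gives $\phi=e^w\Phi$ on $|\tau|\le r$, with $w$ holomorphic and bounded.

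*Step 3: the splitting has zero mean.* Let $\beta$ and $A$ be the pullbacks of $y\,dx$ and $A_g$ by the chart. Exactness and $P^s=TP^u$ give $A(P^s)=A(P^u)$.

For real $\tau$, let $z=\gamma^u(\tau)$. Let $I$ be the segment, vertical in the incoming coordinates, from a point $z'$ of the stable manifold to $z$. The integrals of $\beta$ along the separatrices from $z$ to $Fz$ and from $z'$ to $Fz'$ are $A(z)-A(P^u)$ and $A(z')-A(P^s)$. Also $\int_{FI}\beta-\int_I\beta=A(z)-A(z')$. So the closed curve formed by these four arcs has zero signed area. In the incoming coordinates, by (5.2), this means
$$\int_\tau^{\tau+\lambda}\phi\,(1+b')\,dt=O(\lambda\phi(\tau)^2).\tag{5.4}$$
Suppose that $\phi$ has no zero on $[0,\lambda]$, and apply (5.4) at the minimum of $|\phi|$ there. With (5.3) this gives $|\phi(\tau)|\le C\phi(\tau)^2$, contradicting $\phi\to0$. So $\phi$ and $\Phi$ vanish at some $\tau_0\in[0,\lambda]$.

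*Step 4: the splitting is a sine.* From $\Phi(\tau_0)=0$, (4.2) and $\kappa<4\pi\rho$, we get $|\Phi_0|\le3|\Phi_1|$. Hence $|\phi|\le Ce^{-4\pi r/\lambda}$ on $|\tau|\le r$. By (5.3), the increments of $b$ and $w$ over a step $\lambda$ obey the same bound.

Apply Proposition 8.1 to $b(rz)-b(0)$ and $w(rz)-w(0)$, with the nodes $j\lambda/r$, $1\le j\le r/(10\lambda)$. On $|\tau|\le r/20$ we obtain
$$b-b(0),\ \ b',\ \ w-w(0)=O(\vartheta),\qquad\vartheta:=e^{-2c/\lambda},\quad 2c:=\min\Big\{\frac r8,\frac{4\pi\rho-\kappa}2\Big\}.$$
Now (5.4) at $\tau_0$ gives $\Phi_0=O(\vartheta|\Phi_1|)$. Put $\eta=\lambda/2\pi$. There are $\tau_1\in[0,\lambda]$ and a number $Z>0$, comparable to $|\Phi_1|$, such that
$$\phi(\tau_1+\eta x)=Z\big(\sin x+O(\vartheta/\lambda)\big)\qquad\text{for }(x,0)\in B_\lambda.\tag{5.5}$$
Since $\det DG=1$ and $b',\phi'=O(\vartheta)$, we also have
$$G(\tau,h)=\big(\tau+b(0)+O(\vartheta+|h|),\ \ \phi(\tau)+h(1+O(\vartheta+|h|))\big).\tag{5.6}$$

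*Step 5: the return map.* Put $h_m=e^{-b(0)-m\lambda}$ and $K_m=Z/(\eta h_m)$. These numbers form the progression $\mathcal K$. If $K_m\in[\lambda^3,\lambda^{-1/3}]$, then $Z\le h_m\le\vartheta$, so $2n<m=O(\lambda^{-2})$.

Take a point with incoming coordinates $(\bar\tau,\bar h)$, where $\bar\tau$ is small and $\bar h/h_m$ is close to $1$. Apply $F^n$, then $T^{-1}$, then (5.1) a total of $m-2n$ times, and then $F^n$. On real points this composition is $g'^{-1}g^m$. By induction, the orbit under (5.1) stays in its bidisc and follows the linear orbit with relative error $O(mh_m)$. The resulting outgoing coordinates are
$$\big(\bar\tau+m\lambda+\log\bar h+O(mh_m),\ \ \bar h(1+O(mh_m))\big).\tag{5.7}$$

Substitute $\tau=\tau_1+\eta x$ and $h=h_m(1+\eta y)$ in $\chi\circ\Psi^u$, for $|x|,|y|<\lambda^{-3/4}$. This is a chart, and it projects injectively by condition 3. By (5.5)–(5.7) and (5.2), the exact pair $(g'^{-1}g^m,g)$ reads on $B_\lambda$ as $(M_{\eta,K_m},\mathsf T_{2\pi})$ with error $O(\lambda^{-3}\vartheta)\le e^{-c/\lambda}$.

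For the pendulum data, $\rho>1.4$ and $4\pi\rho-\kappa>6$. So $r$ and $c$ can be chosen independent of $\delta$ and $C_0$. ∎

### 5.2. Layers reproduce themselves

**Proposition 5.3.** *There is an absolute constant $\lambda_*>0$ with the following property. If $f$ has a $(\lambda,\sigma)$-layer with $\lambda,\sigma\le\lambda_*$, then it has $(\lambda',e^{-c_*/\lambda'})$-layers with arbitrarily small $\lambda'>0$.*

*Proof.* *Step 1: constants.* Let $a(\cdot)$ be the function in Corollary 8.2, and put
$$b_2=\min\{c_*/10,\,1/2\},\qquad b_1=a(b_2),\qquad\delta=a(b_1)/13.$$
Use the pendulum data with this $\delta$. Let $F_{\eta,\varepsilon}$ be $M_{\eta,\varepsilon^2}$ written in the coordinates $(x,y/\varepsilon)$. Choose $C_0$ so that $\sup|F_{\eta,\varepsilon}-\mathrm{id}-\varepsilon X|<(C_0-1)|\varepsilon|^2$ for all complex $|\eta|\le1$ and small $\varepsilon$. The function
$$\Xi(\eta,\varepsilon):=e^{\pi^2/\varepsilon}\,\Phi_1(F_{\eta,\varepsilon})$$
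is holomorphic. Let $s>0$ be small and $s/2\le|\varepsilon|\le2s$. By (4.2) and $1/\lambda(F)=1/\varepsilon+O(1)$,
$$|e^{\pi^2/\varepsilon}\Phi_1(F)|\le Ce^{2\pi\delta/|\varepsilon|}\le e^{13\delta/s}\qquad\text{for all }F\in\mathcal F_\varepsilon.\tag{5.8}$$
Rescaling $y$ changes angles by at most a factor $C/\varepsilon$. So (4.3) and Lemma 4.5 give
$$|\Xi(0,\varepsilon)|\ge\varepsilon^C\qquad\text{for small }\varepsilon>0.\tag{5.9}$$

Consider the statement

> $\mathcal H(s)$: the map $f$ has a $(\lambda,e^{-c_*/(3s)})$-layer with $\lambda\le3s$ and $|\Xi(\lambda/2\pi,s)|\ge e^{-b_1/s}$.

We show that $\mathcal H(s)$ implies $\mathcal H(s/2)$ for all $s\le s_0$, where $s_0$ is an absolute constant.

*Step 2: candidates.* Assume $\mathcal H(s)$ and let $\eta=\lambda/2\pi$. The numbers $\sqrt K$, $K\in\mathcal K$, have gaps less than $2s^2$ in $[s,1.04s]$. Select at least $1/(100s)$ of them in this interval, at mutual distances at least $s^2$, and call them $\varepsilon_j$.

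Let $F_j$ be the corresponding copy, in the coordinates $(x,y/\varepsilon_j)$. It satisfies conditions 1–3 of Definition 2.2, and it differs from $F_{\eta,\varepsilon_j}$ by at most $s^2e^{-c_*/(4s)}$ on $\Omega$. Hence
$$F_{\eta,\varepsilon_j}+z(F_j-F_{\eta,\varepsilon_j})\in\mathcal F_{\varepsilon_j}\qquad\text{for }|z|\le e^{c_*/(4s)}.$$
The Schwarz lemma in $z$, with (5.8) and $13\delta\le b_2\le c_*/10$, gives
$$|e^{\pi^2/\varepsilon_j}\Phi_1(F_j)-\Xi(\eta,\varepsilon_j)|\le\tfrac12e^{-b_2/s}.\tag{5.10}$$
In the same way, $\lambda_j:=\lambda(F_j)$ is exponentially close to $\lambda(F_{\eta,\varepsilon_j})=2\operatorname{arsinh}(\varepsilon_j/2)$.

*Step 3: two exclusions.* Apply Corollary 8.2, with $b=b_2$, to $z\mapsto\Xi(\eta,s+sz/2)$ at the points $2(\varepsilon_j/s-1)$. Its hypotheses follow from (5.8) and $\mathcal H(s)$. With fewer than $1/(300s)$ exceptions,
$$|\Xi(\eta,\varepsilon_j)|\ge e^{-b_2/s}.\tag{5.11}$$
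Apply it again, with $b=b_1$, to $z\mapsto\Xi(10sz,s/2)$ at the points $\lambda_j/(20\pi s)$, which are $s/100$-separated. The hypotheses now follow from (5.8) and (5.9). With fewer than $1/(300s)$ exceptions,
$$|\Xi(\lambda_j/2\pi,s/2)|\ge e^{-b_1/s}.\tag{5.12}$$

Some $j$ satisfies both inequalities. By (5.10) and (5.11), $|\Phi_1(F_j)|\ge e^{-11/\varepsilon_j}$. Proposition 5.2 gives a $(\lambda_j,e^{-c_*/\lambda_j})$-layer. Since $\lambda_j\le3s/2$, this layer and (5.12) prove $\mathcal H(s/2)$.

*Step 4: the start.* By (5.9) we may assume $|\Xi(0,s_0)|>e^{-b_1/s_0}$. By continuity in $\eta$, any layer with sufficiently small $\lambda$ and $\sigma$ gives $\mathcal H(s_0)$. Induction completes the proof. ∎

### 5.3. Two parameters from a layer

**Proposition 5.4.** *Suppose that $f$ has $(\lambda,e^{-c_*/\lambda})$-layers with arbitrarily small $\lambda$. Then $\mathcal R(f)$ contains every map of $\mathcal Q_2$ with $c_0=c_1$.*

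*Proof.* Fix $A\in\mathbb R$ and $B>0$, and let $\eta=\lambda/2\pi\to0$ along the given layers. Put $L=2\pi N-\pi/2$ and $L'=2\pi\lfloor\sqrt N\rfloor$, with integers $N$ chosen so that $8\eta L'L^4\to B$. For $K$ near $2L$, let
$$\xi^*=\arcsin(2/K),\qquad\nu(K)=2L-2\xi^*-K\cos\xi^*.$$
Then $\nu'=-1+o(1)$, and $\nu$ vanishes at a point $2L+o(1)$. The gaps of $\mathcal K$ there are $O(L\eta)=o(L^{-3})$. So we can choose $K\in\mathcal K$ with $K^3\nu(K)/2\to A$. Note that $K=O(\lambda^{-2/9})$.

Let $V(p)=(e^{\eta p}-1)/\eta$. Orbits of $M_{\eta,K}$ are described by $y_i=V(x_i-x_{i-1})$ and
$$V(x_{i+1}-x_i)-V(x_i-x_{i-1})=K\sin x_i.$$
Substitute $x_{2j}=(-1)^j(\xi_j-L)$ and $x_{2j+1}=(-1)^j(\zeta_j-L')$, with bounded complex $\xi_j,\zeta_j$. For $p,p'=O(K)$ we have $V(p)-V(p')=(p-p')(1+\eta(p+p')/2+O(\eta^2K^2))$. The equations become
$$\begin{aligned}\zeta_j-\zeta_{j-1}+2L-2\xi_j-K\cos\xi_j&=(-1)^j\,2\eta LL'(1+o(1)),\\ \xi_j-\xi_{j+1}+2L'-2\zeta_j-K\sin\zeta_j&=O(K^{-3}).\end{aligned}$$
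Let $\zeta^*=o(1)$ solve $K\sin\zeta^*+2\zeta^*=2L'$. Put $\xi_j=\xi^*+2Y_j/K^2$ and $\zeta_j=\zeta^*+2W_j/K^3$. Multiply the two equations by $K^3/2$ and $K^2/2$. Uniformly for bounded complex $Y,W$, they converge to
$$W_j-W_{j-1}+Y_j^2+A=(-1)^jB,\qquad W_j=Y_j-Y_{j+1}.$$
For the variables $Y_j+1$ this is (4.1), with $c_j=1$ and $\mu_j=1+A-(-1)^jB$.

So in the coordinates $(W_{-1},Y_0)$, the map $M_{\eta,K}^4$ converges to an affine conjugate of this period map. The normalized Jacobians of the coordinates tend to $1$. The orbits involved lie in $B_\lambda$, and the error $e^{-c_*/\lambda}$ is magnified only by a power of $K$. Lemma 4.1 therefore gives all the maps with $c_0=c_1=1$ and $\mu_0<\mu_1$. The others follow by shifting the index, passing to limits and rescaling. ∎

### 5.4. Simultaneous tangencies in $\mathcal Q_m$

We now work in an anti-integrable regime, in the sense of [2]. Fix $m\ge2$ and consider
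$$z_i^2=1+\ell_iz_{i-1}+r_iz_{i+1},\tag{5.13}$$
with $m$-periodic nonzero coefficients satisfying $\prod_{i=0}^{m-1}\ell_i=\prod_{i=0}^{m-1}r_i=:J$. For positive coefficients, the substitution $y_i=s_iz_i$ with $(s_{i+1}/s_i)^3=r_i/\ell_{i+1}$ turns (5.13) into (4.1). If $m=2$ and $\ell_i=r_i$, it gives $c_0=c_1$.

Call the sites $i\in m\mathbb Z$ *nodes*, and the other sites *digits*. We allow complex coefficients with
$$|\ell_0-\tfrac12|,\ |r_0-\tfrac12|\le\tfrac1{100},\qquad|\ell_i|,\ |r_i|\le\theta\ \text{ at the digits},$$
where $\theta$ is small.

A *word* is a sequence of signs $\sigma_i$, $1\le i<n$, where $n$ is a multiple of $m$ or infinite. We require that $\sigma_1=-1$ and that no node has two negative neighbours. Put
$$\bar z_i=\sigma_i\ \text{ at digits},\qquad\bar z_i=\sigma_i\sqrt{1+\ell_0\sigma_{i-1}+r_0\sigma_{i+1}}\ \text{ at nodes}.$$
Left words, on the sites $i\le-1$, are defined in the same way.

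**Lemma 5.5.** *For each word and $|a|,|b|\le1$, there is a unique solution of (5.13) on the sites of the word with $z_0=a$, with $z_n=b$ if $n<\infty$, and with $z_i=\bar z_i+O(\theta)$. It is holomorphic in $a$, $b$ and the coefficients. Suppose that two such solutions $z,z'$ have the same $a$ and that $\bar z_i=\bar z_i'$ for $i<j$. Then, for $1\le i<j$,*
$$z_i'-z_i=q_i(z_{i+1}'-z_{i+1}),\qquad q_i=\frac{r_i}{z_i+z_i'-\ell_iq_{i-1}}=\frac{r_i}{2\bar z_i}(1+O(\theta)),\tag{5.14}$$
*where $q_0=0$. The mirror statement holds with $\ell$ and $r$ exchanged.*

*Proof.* Write (5.13) as $z_i=\sigma_i\sqrt{1+\ell_iz_{i-1}+r_iz_{i+1}}$ and eliminate the nodes. The resulting map on the digits is a contraction of $\{|z_i-\sigma_i|\le1/10\}$, with constant $O(\theta)$. Subtracting the two recurrences gives the formula for $q_i$. One of the sites $i-1,i$ is a digit, so $\ell_iq_{i-1}=O(\theta)$ by induction. ∎

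To a pair consisting of an infinite left word and an infinite right word, associate the function
$$\varphi(a)=a^2-1-\ell_0z_{-1}(a)-r_0z_1(a)=a^2+\ell_0+r_0-1+O(\theta).$$
It has one critical point near $0$. We call its critical value the *offset* of the pair. A zero offset corresponds to a quadratic tangency of an unstable leaf and a stable leaf.

The next lemma creates further tangencies by matching products of multipliers, a mechanism familiar from [15].

**Lemma 5.6.** *For a sequence of values $\theta\to0$, there are a real-analytic $(m+1)$-parameter family of recurrences (5.13), a real parameter value $t^*$, and $m+1$ pairs of words with the following properties.*

1. *The offsets vanish at $t^*$ and are local coordinates there.*
2. *At $t^*$ we have $\ell_0,r_0=\frac12+o(1)$, and the other coefficients lie in $[\theta/4,\theta/2]$.*

*For $m=2$ there is also such a family with $\ell_i=r_i$, having two parameters and two pairs of words.*

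*Proof.* *Step 1: the words.* We first define a base pair. On the right, the digits in $(0,m)$ are negative and all later digits are positive. On the left, the digits in $(-(i+1)m,-im)$ are negative for even $i\ge0$ and positive for odd $i$. Choose the signs at the nodes so that
$$\sigma_1\cdots\sigma_{im}=1,\qquad\sigma_{-1}\cdots\sigma_{-im}=-1\qquad(i\ge1).$$

To *flip* a word at a site, change its sign there. If the site is a digit, also make all more distant signs positive. For a large integer $n$, define $m$ further pairs by flipping the base words at the following sites:

- pair $1$: at $m$ and $-m$;
- pair $i$, for $2\le i\le m-1$: at $m+i$ and $-m-i$;
- pair $m$: at $nm$ and $-(n+1)m$.

These flips produce words, and they leave $\bar z$ unchanged before the flipped site. By (5.14), a flip at $j$ changes $r_0z_1$ by $R_j(1+O(j\theta))$, and a flip at $-j$ changes $\ell_0z_{-1}$ by $L_j(1+O(j\theta))$, provided that $j\theta\le1$. This is uniform in $a$, and
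$$R_j=-2\bar z_j\,r_0\prod_{i=1}^{j-1}\frac{r_i}{2\bar z_i},\qquad L_j=-2\bar z_{-j}\,\ell_0\prod_{i=1}^{j-1}\frac{\ell_{-i}}{2\bar z_{-i}}.$$

*Step 2: the parameters.* Put
$$t_0=\ell_0+r_0-1,\qquad t_i=\log\prod_{j=0}^{i-1}\frac{r_j}{\ell_{-j}}\quad(1\le i\le m-1),\qquad Q=\sqrt{\frac{1-\ell_0+r_0}{1+\ell_0-r_0}}.$$
Our choice of signs gives, for $2\le i\le m-1$,
$$\frac{R_m}{L_m}=-Q,\qquad\frac{R_{m+i}}{L_{m+i}}=-\frac{e^{t_i}}Q,\qquad\frac{L_{(n+1)m}}{R_{nm}}=-J\,\Pi_n.$$
Here $\Pi_n$ depends only on $\ell_0,r_0$, and is positive when they are real. At the right nodes after the first we have $|\bar z|>1.4$, and at the left nodes we have $|\bar z|<1.02$. Hence $|\Pi_n|\ge1.3^n/C$.

Put $t_m=\log(J\Pi_n)$ and impose $\ell_1=\dots=\ell_{m-1}$. Then $t=(t_0,\dots,t_m)$, ranging over a small fixed polydisc, determines all coefficients holomorphically. They are positive for real $t$. The digit coefficients are exponentially small in $n$, so all the errors $O(j\theta)$ above tend to zero as $n\to\infty$.

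*Step 3: the offsets.* Let $\nu_0,\dots,\nu_m$ be the offsets of the base pair and the other pairs. A nondegenerate critical value depends in a Lipschitz way on the function. Therefore, uniformly in $t$ as $n\to\infty$,
$$\nu_0\to t_0,\qquad\frac{\nu_0-\nu_1}{L_m}\to1-Q,\qquad\frac{\nu_0-\nu_i}{L_{m+i}}\to1-\frac{e^{t_i}}Q,\qquad\frac{\nu_0-\nu_m}{R_{nm}}\to1-e^{t_m}.$$
Since $Q=1+t_1/2+O(|t|^2)$, the limit system has a nondegenerate zero at $t=0$. For large $n$ the offsets therefore have a nondegenerate common zero at a real point $t^*=o(1)$. Take $\theta=3\ell_1(t^*)$, and restrict the family to a small complex neighbourhood of $t^*$.

For the last assertion, fix $t_1=0$ and omit pair $1$. ∎

### 5.5. From $p$ tangencies to $\mathcal Q_p$

**Lemma 5.7.** *Suppose that $\mathcal R(f)$ contains the period maps of the real members of the families in Lemma 5.6, and that these families have $p$ pairs of words. Then $\mathcal Q_p\subset\mathcal R(f)$.*

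*Proof.* Fix target coefficients $c_j\ne0$ and $\mu_j$, $j\in\mathbb Z/p$. Fix one family with small $\theta$, and let $\varphi_j$ be the functions of its pairs. Below, $N\to\infty$ with this family fixed.

*Step 1: connecting words.* Form a finite word $w_j$ from three pieces:

- the first $N$ periods of the right word of pair $j$;
- a middle stretch with positive digits, containing $N^2$ interior nodes;
- the $N$ periods nearest to $0$ of the left word of pair $j+1$.

Make the first $k_j$ interior nodes of the middle stretch negative, and its other nodes positive.

Let $U_j(a,b)$ and $V_j(a,b)$ be the values at the first and last sites of $w_j$, given by Lemma 5.5. The length of $w_j$, counted between its boundary sites, is a multiple of $m$. Cramer's rule for the linearized system, together with $\prod\ell_i=\prod r_i$, gives
$$\Delta_j:=r_0\,\partial_bU_j=\ell_0\,\partial_aV_j=r_0\prod_iq_i,$$
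where $q_i$ is as in (5.14) with $z'=z$. The product has $O(N^2)$ factors. So the derivatives of $\log\Delta_j$ in $a$, $b$ and $t$ are $O(N^2)$.

*Step 2: tuning the couplings.* Evaluate $\Delta_j$ at $t^*$ and at the critical points of $\varphi_j$ and $\varphi_{j+1}$.

Increase $k_j$ by one. By (5.14) and its mirror, $|z_i|$ changes by $O(\theta2^{-d})$ at distance $d$ from the altered node. The recursion for $q_i$ then shows that $\Delta_j$ changes sign and that $\log|\Delta_j|$ changes by $O(\theta)$. The constant here is independent of $\theta$.

Next we compare $k_j=0$ with $k_j=N^2$. We have
$$\log|q_i|=\log r_i-\log|2z_i|+\frac{\ell_ir_{i-1}}{4z_iz_{i-1}}+O(\theta^2).$$
Sum this over one period of a stretch with positive digits and with all nodes of sign $\sigma$. Put $e=\ell_1+r_{m-1}\ge\theta/2$. Up to factors $1+o(1)$, the first-order terms that depend on $\sigma$ are:

- $-\sigma\sqrt2\,e/2$, from $\log|z_i|$ at the digits;
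- a term of the same sign, from $\log|z_i|$ at the node;
- $\sigma\sqrt2\,e/16$, from the fractions.

Hence there is $A_0<0$, independent of $j$ and $N$, such that the sum is at most $A_0-\theta/5$ for $\sigma=1$ and at least $A_0+\theta/5$ for $\sigma=-1$.

Put $\Delta=e^{A_0N^2}$. The outer pieces of $w_j$ contribute $O(N)$ to $\log|\Delta_j|$. So as $k_j$ runs from $0$ to $N^2$, the quantity $\log|\Delta_j/\Delta|$ passes from large negative to large positive values in steps $O(\theta)$. Choosing $k_j$ of the right parity, we obtain
$$\Delta_j/\Delta=c_j(1+O(\theta)).\tag{5.15}$$

*Step 3: tuning the offsets.* Concatenate the words $w_j$ periodically, with values $a_j$ at the nodes between them. The result solves (5.13) if and only if, for all $j$,
$$E_j(a_{j-1},a_j,a_{j+1};t):=a_j^2-1-\ell_0V_{j-1}(a_{j-1},a_j)-r_0U_j(a_j,a_{j+1})=0.$$
By (5.14), $E_j=\varphi_j(a_j;t)+O(2^{-N})$ on a fixed complex domain.

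Consider the $2p$ equations $E_j=\Delta^2\mu_j$ and $\partial_2E_j=0$ for $t$ and a $p$-periodic sequence $a_j^*$, where $\partial_2$ differentiates the middle argument. Their limit is $\varphi_j=\varphi_j'=0$. This system is nondegenerate, because $\varphi_j''\ne0$ and the offsets are local coordinates. So there is a real solution within $O(2^{-N})$ of the limiting one. By Step 1, (5.15) remains true at this solution.

*Step 4: rescaling.* Put $a_j=a_j^*+\Delta y_j$. Uniformly for bounded complex $y$,
$$\Delta^{-2}E_j=\mu_j+\tfrac12\varphi_j''\,y_j^2-\frac{\Delta_{j-1}}\Delta y_{j-1}-\frac{\Delta_j}\Delta y_{j+1}+o(1),$$
where $\frac12\varphi_j''=1+O(\theta)$.

Use $(y_{-1},y_0)\mapsto(V_{-1}(a_{-1},a_0),a_0)$ as coordinates in the phase plane of (5.13). Their Jacobian is proportional to $\Delta_{-1}(a_{-1},a_0)$, so after normalization it tends to $1$. Solve the equations $E_j=0$ successively for $y_1,\dots,y_p$. Along a subsequence, this shows that an iterate of the period map of (5.13) converges to the period map of a recurrence whose coefficients are within $O(\theta)$ of those of (4.1). By Lemma 4.1 this limit belongs to $\mathcal R(f)$. Now let $\theta\to0$ and use that $\mathcal R(f)$ is closed. ∎

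### 5.6. The final step of the proof

*Proof of Theorem 1.* Fix $\kappa'\in(\kappa,4\pi\rho)$. For small $\varepsilon$, Lemma 4.5 gives $|\Phi_1(F)|\ge e^{-\kappa'/\varepsilon}$. Proposition 5.2, with $\kappa'$ in place of $\kappa$, gives a layer with $\lambda,\sigma\le\lambda_*$ once $\varepsilon$ is small enough. By Propositions 5.3 and 5.4, $\mathcal R(f)$ contains the maps of $\mathcal Q_2$ with $c_0=c_1$.

The last assertion of Lemma 5.6 and Lemma 5.7 give $\mathcal Q_2\subset\mathcal R(f)$. The same two lemmas show that $\mathcal Q_m\subset\mathcal R(f)$ implies $\mathcal Q_{m+1}\subset\mathcal R(f)$ for every $m\ge2$. By Lemma 4.2, $f$ is universal. ∎

## 6. Applications to explicit models

### 6.1. The standard map

#### Verifying the conditions of Definition 2.2

The lift $S_k$ commutes with $\mathsf T_{2\pi}$, and $A_{S_k}$ is $2\pi$-periodic in $x$. So the pair $(S_k,\mathsf T_{2\pi})$ is exact. We call a map of the cylinder or the torus *exact* if it has a lift with these two properties.

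Let $k=\varepsilon^2$, and use the chart $(x,y)\mapsto(x,\varepsilon y)$ and the pendulum data with $\delta=1/10$. Conditions 1–3 are immediate for large $C_0$. Condition 4 follows from (4.3), since $\pi^2<11$. The maps $S_k$ and $S_{-k}$ are conjugate by a translation. Theorem 1 and Remark 3.1 now give the following result.

#### Conclusion

**Theorem 2.** *There are $k_0,R>0$ such that $S_k$ is universal, on the cylinder and on the torus, for every $0<|k|<k_0$. For each such $k$ there is $\sigma>0$ with the following property. Every exact real-analytic area-preserving diffeomorphism whose lift extends holomorphically to $\{|x|,|y|<R\}$, and is within $\sigma$ of $S_k$ there, is universal.*

### 6.2. The Hénon map

#### Verifying the conditions of Definition 2.2

The fixed points of $H_a$ appear at $a=-1$. For $a>-1$, put $\varepsilon^2=2\sqrt{1+a}$ and $y_n=-1-\sqrt{1+a}+\varepsilon^2x_n$. The recurrence of $H_a$ becomes
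$$x_{n+1}-2x_n+x_{n-1}=\varepsilon^2(x_n-x_n^2).$$
So $H_a$ is affinely conjugate to $(x,y)\mapsto(x+\varepsilon y',y')$, with $y'=y+\varepsilon(x-x^2)$.

The limit field is $X=(y,x-x^2)$. Its separatrix $x=\frac32\cosh^{-2}(\tau/2)$ is holomorphic for $|\operatorname{Im}\tau|<\pi$. Take $\mathsf T=g'=\mathrm{id}$, $\rho=2$, $\kappa=20$ and a large bidisc $\Omega$.

Condition 4 follows from a theorem of Gelfreich and Brännström [12]; see also [3]. It states that the tangent vectors to the naturally parametrized separatrices at a primary homoclinic point span the area
$$2\pi\lambda^{-2}e^{-2\pi^2/\lambda}(|a_0|+o(1)),$$
where $e^\lambda$ is the multiplier. Gelfreich and Sauzin [13] proved that $a_0\ne0$ for the Hénon family. The rescaling changes the area by a power of $\varepsilon$, and $2\pi^2<20<8\pi$. This input is used only in Theorems 3 and 4.

#### Conclusion

**Theorem 3.** *There are $a_1>-1$ and $R>0$ such that $H_a$ is universal for every $a\in(-1,a_1)$. For each such $a$, every real-analytic area-preserving diffeomorphism of the plane that extends holomorphically to $\{|x|,|y|<R\}$, and is sufficiently close to $H_a$ there, is universal.*

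### 6.3. Homoclinic tangencies

**Theorem 4.** *Let $f_\mu$ be a real-analytic family of area-preserving diffeomorphisms of $\mathcal M$. Suppose that at $\mu=0$ a periodic saddle has a quadratic homoclinic tangency, which unfolds with nonzero speed. Then there are open intervals of parameters, accumulating at $0$, on which every $f_\mu$ is universal.*

*In particular, the parameters $k$ for which $S_k$ is universal on the torus contain an open dense subset of a half-line $(k_1,\infty)$.*

*Proof.* We repeat the usual Hénon rescaling (see [15]) on complex domains. Pass to an iterate that fixes the saddle and has positive multipliers. In Moser's coordinates [20], which can be taken area-preserving and analytic in $\mu$, this iterate is
$$(u,v)\mapsto(u\Lambda(uv),\ v/\Lambda(uv)).$$
The passage along the tangent orbit is a holomorphic map $(u,v)\mapsto(\alpha,\beta)$ near a point $(u^-,0)$. At this point, for $\mu=0$,
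$$\alpha=\partial_u\alpha=0,\qquad d:=\tfrac12\partial_u^2\alpha\ne0,\qquad\partial_\mu\alpha\ne0.$$
Also $bc=-1$, where $b=\partial_u\beta$ and $c=\partial_v\alpha$.

Describe a passage of $n$ steps near the saddle by its initial $v$ and its final $u$. Let $\Delta=\Lambda(0)^{-n}$. The conserved product $I$ solves $I\Lambda(I)^n=uv$. So, on a fixed complex domain, the other two coordinates are
$$u_{\rm in}=\Delta u+O(n\Delta^2),\qquad v_{\rm out}=\Delta v+O(n\Delta^2).$$
The return map $(v,u)\mapsto(\bar v,\bar u)$ is given by $\bar v=\beta(u,v_{\rm out})$ and $u_{\rm in}(\bar v,\bar u)=\alpha(u,v_{\rm out})$.

Fix $A\in\mathbb R$. The implicit function theorem gives real $(v_n,u_n,\mu_n)$, with $\mu_n\to0$, at which
$$v=\beta,\qquad\partial_u\alpha=0,\qquad\alpha-u_{\rm in}=\Delta^2A.$$
Put $v=v_n+\Delta x$ and $u=u_n+\Delta y$. By Cauchy estimates, the return map converges on compact subsets of $\mathbb C^2$ to
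$$(x,y)\mapsto(by,\ A+cx+dy^2).$$
The normalized Jacobian of these coordinates tends to $1$, and we make it constant as in Lemma 4.1.

Choose $A$ so that the limit is affinely conjugate to a map $H_a$ from Theorem 3. Let $g$ be the lift of the return iterate. For large $n$, the exact pair $(g,\mathrm{id})$ gives a weak loop for $f_{\mu_n}$, with the data and size of §6.2. By Remark 3.1, the same holds for all $\mu$ near $\mu_n$. Theorem 1 applies.

For the last assertion we use Duarte's theorem [6]: the parameters at which $S_k$ generically unfolds a quadratic homoclinic tangency are dense in a half-line. ∎

## 7. Which dynamics occur for the standard and Hénon maps

**Corollary 7.1.** *Let $f$ be any of the universal maps in Theorems 2–4. Every nonempty $C^r$-open set of smooth area-preserving embeddings of the closed disc contains a renormalized iterate of $f$. In particular:*

1. *For each $d$, the vectors formed by the rotation angle and the first $d$ Birkhoff coefficients of the elliptic periodic orbits of $f$ are dense, up to rescaling of the area form.*
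2. *The Hausdorff dimensions of the horseshoes of $f$ are dense in $[0,2]$.*

*Proof.* The first assertion restates universality. For item 1, approximate a polynomial Birkhoff normal form with an irrational rotation angle. Its fixed point persists, and the invariants in question depend continuously on a finite jet. For item 2, approximate an affine area-preserving horseshoe with two legs and expansion $\Lambda>2$. Its dimension is $2\log2/\log\Lambda$, and the dimension of a surface horseshoe varies continuously with the map [18]. ∎

Thus every phenomenon that persists under smooth perturbations, for some area-preserving map of a disc, occurs for every standard map with a small nonzero parameter.

## 8. Appendix

We prove an elementary interpolation estimate. Its corollary plays the role of Cartan's lemma on the small values of a holomorphic function.

**Proposition 8.1.** *Let $g$ be holomorphic in the unit disc, with $|g|\le A$. Let $z_1<\dots<z_n$, $n\ge2$, be points of $[-\frac1{10},\frac1{10}]$ at mutual distances at least $d$. Then, for $|z|\le\frac1{10}$,*
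$$|g(z)|\le2A\,4^{-n}+\Big(\frac2{nd}\Big)^n\max_j|g(z_j)|.$$

*Proof.* By Hermite's formula [25], $g$ differs from its Lagrange polynomial by at most $\frac{10}9A(2/9)^n$ on $|z|\le1/10$. The absolute values of the Lagrange basis polynomials sum to at most
$$\sum_{j=1}^n\frac{(5d)^{1-n}}{(j-1)!\,(n-j)!}=\frac{(2/(5d))^{n-1}}{(n-1)!}\le\Big(\frac{2e}{5nd}\Big)^{n-1}.$$
Since $nd\le2/5$, the result follows. ∎

**Corollary 8.2.** *For every $b>0$ there is $a=a(b)\in(0,\min\{b,10^{-3}\})$ such that the following holds for all small $s>0$. Let $g$ be holomorphic in the unit disc, with $|g|\le e^{a/s}$ and $|g(0)|\ge e^{-a/s}$. Then any $s/100$-separated subset of $[-\frac1{10},\frac1{10}]$ on which $|g|<e^{-b/s}$ has fewer than $1/(300s)$ points.*

*Proof.* Choose $a$ so small that $a+3a\log(100/a)<b$. If the conclusion fails, apply Proposition 8.1 at $z=0$ to $n=\lceil2a/s\rceil$ of the points. This gives
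$$e^{-a/s}\le2e^{a/s}\,4^{-2a/s}+(100/a)^{3a/s}e^{-b/s}.$$
Both terms on the right are $o(e^{-a/s})$ as $s\to0$, a contradiction. ∎
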